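# Private information retrieval with logarithmic communication from entangled servers

Claude

*Autonomous unpublished manuscript*

## Abstract

We show that two servers sharing EPR pairs can offer information-theoretic private information retrieval on an $n$-bit database with $O(\log n)$ bits of classical communication, which is optimal. The user is classical. Privacy holds against a malicious server, even if that server prepared the entanglement. With $k$ servers, the protocol tolerates $k-1$ colluding ones. Without any setup, $\tilde O(\log^2 n)$ qubits of communication suffice. The best previous two-server bound against a malicious server was $2^{O((\log\log n)^2)}$.

The main tool is the $N$-sum box of Allaix et al., which was designed to save a factor of two in download cost. We run it on inputs in superposition, which lets the user verify that the servers have forgotten those inputs.

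## 1. Introduction

In private information retrieval (PIR) [7], each of $k$ servers holds $x\in\{0,1\}^n$. A user wants $x_i$ without revealing $i$. The central question is how much total communication this needs when $k$ is constant.

### Previous results

**Classical protocols.** For two servers, Chor et al. [7] achieved $O(n^{1/3})$ and Dvir and Gopi [9] achieved $2^{O(\sqrt{\log n\log\log n})}$. The current record is $2^{O((\log\log n)^2)}$, due to Ball, Podolskii and Prior [3], who ask whether polylogarithmic communication is possible. For a constant number $k\ge3$ of servers of which $k-1$ collude, the best bound we know is $O(\sqrt n)$ [22].

**Quantum protocols.** Kerenidis and de Wolf [15] gave a two-server protocol with $O(n^{3/10})$ qubits, since overtaken by the classical bounds. One server needs $\Omega(n)$ qubits [4, 20], even with prior entanglement [2].

If a single server is assumed to follow the protocol exactly, then $O(\sqrt n)$ qubits suffice [17]. Kerenidis et al. [16] reduced this to $\mathrm{polylog}(n)$, and to $O(\log n)$ with linear prior entanglement. Aharonov et al. [2] suggested that a second server might enforce the restriction such protocols need, "thus achieving logarithmic two-server QPIR (which is currently still beyond reach)".

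Liu et al. [18] announce a logarithmic multi-server scheme for specious (honest-looking) servers. They list sublinear information-theoretic security against malicious adversaries as open. The polynomial quantum protocol described by May [19] is for a different primitive, conditional disclosure of secrets. Work on PIR with entangled servers [1, 21] optimizes the download rate for long files, using queries whose length is linear in the number of files.

### Model

Let $n=2^m$. The user has a private channel to each server, and honest servers do not communicate with one another. In a *round*, the user sends one message to each server and receives the replies.

The adversary knows $x$ and controls any fixed set of at most $k-1$ servers. It is computationally unbounded, has a quantum memory of any finite size, and may deviate arbitrarily. The user may abort, and the adversary learns when this happens. A protocol is:

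- *perfectly correct* if an honest execution always outputs $x_i$;
- *$\varepsilon$-private* if the adversary's final states for any two indices are within trace distance $\varepsilon$;
- *$\varepsilon$-sound* if the user outputs a wrong value with probability at most $\varepsilon$.

With *untrusted entanglement*, an honest execution starts with the servers sharing copies of $(|0\rangle^{\otimes k}+|1\rangle^{\otimes k})/\sqrt2$. For privacy and soundness, the adversary chooses the initial state of all these registers, including those of the honest servers. The user shares nothing with anyone. The classical analogue, a shared string chosen by the adversary, is useless because it can be fixed to a constant.

### New results

Throughout, $k\ge2$ and $\lambda\ge2$.

**Theorem 1.** With untrusted entanglement, there is a perfectly correct, $2^{-\lambda}$-private and $2^{-\lambda}$-sound $k$-server PIR protocol with a classical user and
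$$O\big(k(\log n+\lambda\log\lambda)\big)$$
bits of classical communication. It uses $O(\log\lambda)$ rounds and $n2^{O(\lambda)}$ shared states. A two-round version achieves error $\varepsilon$ with $O(k(\log n+\varepsilon^{-2}\log(1/\varepsilon)))$ bits.

For fixed $k$ this is $O(\log n)$, even with error $n^{-1/\log\log n}$. The bound is optimal even without privacy. Indeed, merging the servers and fixing all randomness gives a deterministic protocol for $(x,i)\mapsto x_i$. The matrix of this function has rank $n$, so $\log n-1$ bits are necessary.

**Theorem 2.** Let $\lambda\ge\log\log n$. With no setup, there is a perfectly correct, $2^{-\lambda}$-private, $0$-sound $k$-server PIR protocol with $O(\log n)$ rounds and
$$O\big(k\lambda\log^2 n\,\log(\lambda\log n)\big)$$
qubits of communication.

These two theorems assume that some server is honest. That assumption can be removed at a polynomial cost in $1/\varepsilon$.

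**Theorem 3.** With no setup, there is a perfectly correct protocol with $O(k\varepsilon^{-4}\log^8 n\log\log n)$ qubits of communication, in which the user never announces failure, with the following property. Split the servers into two nonempty groups that do not communicate. Both groups may deviate arbitrarily and share any entangled state. Then each group's final states for any two indices are within trace distance $\varepsilon$.

Theorem 1 achieves the logarithmic two-server QPIR sought in [2]. For constant error it uses linear prior entanglement, like the honest-server protocol discussed there. Theorems 2 and 3 answer the quantum version of the question in [3].

Our protocols are interactive and statistically private. We do not settle the classical question, nor whether $O(\log n)$ is possible without prior entanglement.

## 2. The sum box on superposed inputs

Let $\mathbb F=\mathbb F_q$ with $q=2^\kappa$, so addition and subtraction coincide. Put $\chi(z)=(-1)^{\operatorname{Tr}z}$. The Fourier basis of a register indexed by $V=\mathbb F^N$ consists of the vectors $|V|^{-1/2}\sum_c\chi(p\cdot c)|c\rangle$ for $p\in V$. Define the normalized $k$-party states
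$$|\mathrm{GHZ}_V\rangle\propto\sum_{c\in V}|c\rangle^{\otimes k},\qquad |\Sigma_V(z)\rangle\propto\sum_{w_1+\dots+w_k=z}|w_1,\dots,w_k\rangle .$$
The first is a tensor power of the shared state in our model. Local Fourier transforms turn it into $|\Sigma_V(0)\rangle$.

If each server $j$ adds $z_j$ to its register, then
$$|\Sigma_V(0)\rangle\longmapsto|\Sigma_V(z_1+\dots+z_k)\rangle. \tag{1}$$
This is the GHZ sum box of [1, Example 1] in the Fourier basis. It generalizes the two-sum protocol of Song and Hayashi [21].

The resulting *state* depends only on the sum. So if the inputs $z_j$ are computed from a superposition, branches with the same sum remain coherent. The user can test this coherence, and a server that remembers the branch is likely to fail the test.

We also use ideas from superposition tests [13], certified deletion [6], key recycling [10], authenticated secret sharing [8] and distributed point functions [12]. No results from those papers are needed.

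For vectors $\psi,\phi$ we will use
$$\big\||\psi\rangle\langle\psi|-|\phi\rangle\langle\phi|\big\|_1\le(\|\psi\|+\|\phi\|)\,\|\psi-\phi\|. \tag{2}$$
In Sections 3 and 4 we assume, without loss of generality, that the adversary controls servers $1,\dots,k-1$.

## 3. Proof of Theorem 1

Write $[v]$ for an additive sharing of $v$ among the servers. To *deal* $[v]$, the user sends uniformly random shares with sum $v$. The user picks one uniform secret key $\mu\in\mathbb F$ for the whole protocol.

### 3.1 A substitution procedure

Suppose the servers hold $[1],[\mu],\dots,[\mu^d]$ with $d\ge1$. Let $G:\mathbb F\times\mathbb F^L\to\mathbb F^N$ be a public function with two properties.

- **(G1)** For all $c_0,c_1\in\mathbb F^L$, each coordinate of $t\mapsto G(t,c_0+tc_1)$ agrees on $\mathbb F$ with a polynomial of degree at most $d$.
- **(G2)** For each $e\in\mathbb F^L$ there is a matrix $S_e$ such that $G(t,a+e)=S_eG(t,a)$ for all $t,a$.

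The following procedure gives the servers $[G(\mu,b)]$, for any $b\in\mathbb F^L$ chosen by the user.

**Step 1.** The user draws a fresh uniform $\beta\in\mathbb F$ and deals $[\beta]$ and $[\beta\mu]$. Server $j$ now has a share $s_j$ of $s=(1,\mu,\dots,\mu^d,\beta,\beta\mu)$. Put
$$H(a)=(G(\mu,a),\,a,\,\beta a)\in V:=\mathbb F^{N+2L}.$$
By (G1), for each $c=(c_0,c_1)$ there is a public linear map $\Lambda_c$, independent of $\mu$ and $\beta$, with
$$\Lambda_c s=H(c_0+\mu c_1). \tag{3}$$

**Step 2.** The servers take a fresh $|\mathrm{GHZ}_{\mathbb F^{2L}}\rangle$ in registers $C_j$ and a fresh $|\Sigma_V(0)\rangle$ in registers $W_j$. Server $j$ applies
$$|c,w\rangle\mapsto|c,w+\Lambda_cs_j\rangle.$$
It measures $W_j$ in the standard basis, obtaining $u_j=(g_j,y_j)\in\mathbb F^N\times\mathbb F^{2L}$. It measures $C_j$ in the Fourier basis, obtaining $p_j\in\mathbb F^{2L}$. It sends $(p_j,y_j)$ to the user.

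**Step 3.** The user computes $(p,p')=\sum_jp_j$ and $(a,a')=\sum_jy_j$. It aborts unless
$$p'=\mu p\qquad\text{and}\qquad a'=\beta a.$$
Otherwise it sends $e=a+b$ to all servers.

**Step 4.** Server $j$ keeps $S_eg_j$.

The communication is $O(L\kappa)$ bits per server, regardless of $N$.

**Correctness.** By (1) and (3), the state before the measurements is proportional to
$$\sum_c|c\rangle^{\otimes k}\,|\Sigma_V(H(c_0+\mu c_1))\rangle.$$
Since $H$ is injective, measuring the $W_j$ yields a sharing of some $H(a)$ and leaves $\sum_{z\in\mathbb F^L}|a+\mu z,z\rangle^{\otimes k}$. The Fourier outcomes then have amplitude proportional to
$$\sum_z\chi\big(p\cdot(a+\mu z)+p'\cdot z\big),$$
which vanishes unless $p'=\mu p$. So both tests pass, and $\sum_jS_eg_j=S_eG(\mu,a)=G(\mu,b)$.

### 3.2 The protocol

The user first deals $[1],[\mu],\dots,[\mu^8]$.

**Raising the degree.** Given the powers up to $d=2h$, call the procedure with
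$$L=1,\qquad G(t,z)=(t^\alpha z^\gamma)_{\alpha+\gamma\le d},\qquad b=\mu^h.$$
Properties (G1) and (G2) hold because affine substitutions do not increase total degree. The output includes $[\mu^{\alpha+h\gamma}]$ for all $0\le\alpha,\gamma\le h$, and hence all powers up to $h^2=d^2/4$.

After $j$ calls we therefore have $d=4\cdot2^{2^j}$. After $\lceil\log\kappa\rceil$ calls, $d\ge q-1$.

**Selecting the index.** Let $L=\lceil m/\kappa\rceil$. Identify the indices with elements of $\mathbb F^L$, padding $x$ with zeros. Call the procedure with $b=i$ and
$$G(t,z)=\big(\mathbf 1_{z=v},\ t\,\mathbf 1_{z=v}\big)_{v\in\mathbb F^L}.$$
Property (G1) holds because every function on $\mathbb F$ is a polynomial of degree at most $q-1$. In (G2), $S_e$ is a permutation matrix.

**Answering.** Taking linear combinations with coefficients $x_v$, the servers obtain $[x_i]$ and $[\mu x_i]$. They send these shares. The user adds them to get $(o,o')$, outputs $o$ if $o'=\mu o$, and otherwise aborts.

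The protocol is perfectly correct. It makes $T=\lceil\log\kappa\rceil+1$ calls in $T+1$ rounds and communicates $O(k(m+\kappa\log\kappa))$ bits. Every call has $N=O(q^2+nq)$, so $n\,q^{O(1)}$ shared states suffice.

### 3.3 The line test

We reduce security to a game. For $a\in\mathbb F^L$ define the orthonormal states
$$|\ell_{\mu,a}\rangle=q^{-L/2}\sum_{c_0+\mu c_1=a}|c_0,c_1\rangle.$$
A referee holds a uniform $\mu$ and values $b_1,\dots,b_T$, which may depend on $\mu$. The player starts with no information about them.

In step $t$, the player either quits or submits a register indexed by $\mathbb F^{2L}$, where $L$ may depend on $t$. The referee measures it with the projectors onto the $|\ell_{\mu,a}\rangle$ and the complementary projector. On outcome $a$ it returns $a+b_t$. On the complementary outcome it ends the game.

**Lemma 4.** For every player there is a subnormalized state $\omega$, independent of $\mu$ and the $b_t$, with the following property. On the event that all $T$ tests pass, the joint subnormalized state of $\mu$ and the player is within $2T/\sqrt q$, in trace norm, of $(\text{uniform }\mu)\otimes\omega$.

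*Proof.* Purify the player. On the event that all tests pass, its state is a vector
$$\Psi_\mu=J_TV_T\cdots J_1V_1\psi_0,\qquad J_t=\sum_a|a+b_t\rangle\langle\ell_{\mu,a}|.$$
Here $\psi_0$ is a unit vector, the $V_t$ are contractions, and none of these depends on the referee's data. The referee's replies are classical. We model this by letting the player copy each reply into a register that is traced out at the end.

The operator $J_t^\dagger J_t$ projects onto the span of the $|\ell_{\mu,a}\rangle$. This is also the span of the Fourier vectors indexed by $(\alpha,\mu\alpha)$ for $\alpha\in\mathbb F^L$. Write this projector as $|+\rangle\langle+|+Q_\mu$, where $|+\rangle$ is the uniform superposition and $Q_\mu$ collects the terms with $\alpha\ne0$.

The sets $\{(\alpha,\mu\alpha):\alpha\neq0\}$ are disjoint for distinct $\mu$. Hence every fixed vector $\phi$, possibly entangled with other registers, satisfies
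$$\mathbb E_\mu\|Q_\mu\phi\|^2\le\|\phi\|^2/q. \tag{4}$$

The vector $J_t|+\rangle$ is the uniform superposition on $\mathbb F^L$, whatever $\mu$ and $b_t$ are. So $\bar J_t=J_t|+\rangle\langle+|$ is independent of them, and $J_t-\bar J_t=J_tQ_\mu$. Put $\Phi_0=\psi_0$ and $\Phi_t=\bar J_tV_t\Phi_{t-1}$. Then
$$\Psi_\mu-\Phi_T=\sum_{t=1}^TJ_TV_T\cdots J_{t+1}V_{t+1}\,J_tQ_\mu V_t\Phi_{t-1}.$$
Each $V_t\Phi_{t-1}$ is a fixed vector of norm at most one. By (4), $\mathbb E_\mu\|\Psi_\mu-\Phi_T\|\le T/\sqrt q$. Apply (2) and trace out the purifying registers. ∎

### 3.4 Reduction to the line test

Given an adversary, we build a player, called the simulator. It runs the adversary and holds the honest server's quantum registers. It knows neither $\mu$ nor $i$.

For each shared vector $s$, the simulator keeps a classical record $r$ such that the honest server's share in the corresponding real execution is
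$$s_k=s+r. \tag{5}$$
When a value is dealt, the simulator draws the corrupted shares uniformly and records their sum. This gives the correct distribution and establishes (5).

In a call to the procedure, let $p_A$ and $y_A$ be the sums of the corrupted servers' replies. The simulator applies to $C_kW_k$ the unitary
$$U:|c,w\rangle\mapsto\chi(p_A\cdot c)\,|c,w+\Lambda_cr\rangle.$$
It measures $W_k$ and obtains $u=(g,y)$. If $y\ne y_A$, it quits. Otherwise it submits $C_k$ to the referee, forwards the reply $e$ to the adversary, and records $S_eg$.

**Lemma 5.** Let the referee use the user's values of $b$. The branch of the real execution in which all $T$ calls are accepted is the sum of the simulated accepting branch and a branch of probability at most $1/q$. In the simulated branch, (5) holds throughout.

*Proof.* Assume (5) at the start of a call. The honest server's operation, with outcomes $(p_k,u_k)$, acts on $C_kW_k$ as the bra
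$$q^{-L}\sum_c\chi(p_k\cdot c)\,\langle c|\otimes\langle u_k+H(c_0+\mu c_1)+\Lambda_cr|.$$
The user's first test passes exactly when $p_k=p_A+(\alpha,\mu\alpha)$ for some $\alpha\in\mathbb F^L$. Grouping terms by $a=c_0+\mu c_1$, the bra becomes
$$q^{-L/2}\sum_a\chi(\alpha\cdot a)\,B_{a,u_k},\qquad B_{a,u_k}=\big(\langle\ell_{\mu,a}|\otimes\langle u_k+H(a)|\big)U.$$

No honest party uses $\alpha$ again, so we sum the resulting density operators over $\alpha$. Orthogonality of characters removes the cross terms between different $a$. The map applied is therefore
$$\rho\mapsto\sum_aB_{a,u_k}\,\rho\,B_{a,u_k}^\dagger.$$
This holds for every input state $\rho$, so no assumption on the initial entanglement is needed.

Substitute $u=u_k+H(a)$. The branch passing the first test then has the following exact description. Apply $U$, measure $W_k$ to get $u=(g,y)$, and pass the line test with outcome $a$. Then define $u_k=u+H(a)$. In particular, the user receives
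$$y_A+y_k=(y_A+y)+(a,\beta a).$$

Suppose $y_A=y$. Then the second test passes and the user sends $e=a+b$, as the referee does. The honest server's new share is
$$S_e\big(g+G(\mu,a)\big)=S_eg+G(\mu,b),$$
so (5) is preserved.

Suppose instead that $y_A+y=(\delta,\delta')\ne0$. The second test passes only if $\delta'=\beta\delta$, which holds for at most one $\beta$. In the description above, $y_A$, $u$ and $a$ were generated without using the fresh value $\beta$. So the test passes with conditional probability at most $1/q$. Applying this to the *first* call with $y_A\ne y$ bounds the total probability of all remaining accepting executions by $1/q$. ∎

### 3.5 Privacy and soundness

The index $i$ is used only in the message $e$ of the last call. That message is sent only after all $T$ calls have passed their tests. So every branch that aborts during a call is exactly independent of $i$.

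Now consider the simulated accepting branch. By (5), the user's final sums are
$$(o,o')=(x_i+\delta,\ \mu x_i+\delta'),$$
where the simulator can compute $(\delta,\delta')$ from its records and the adversary's replies. The user accepts exactly when $\delta'=\mu\delta$. The adversary's final state, including this decision, is therefore obtained from $\mu$ and the simulator's state by a map that does not depend on $i$.

By Lemmas 4 and 5, the adversary's final state is within $2T/\sqrt q+1/q$ in trace norm of an operator independent of $i$. The protocol is therefore $(2T/\sqrt q+1/q)$-private.

A wrong output in the simulated branch requires $\delta\ne0$ and $\delta'=\mu\delta$. In the product state of Lemma 4 this has probability at most $1/q$. So the protocol is $(2T/\sqrt q+2/q)$-sound. Taking $\kappa=4\lceil\lambda\rceil+8$ makes both errors at most $2^{-\lambda}$.

For the two-round version, the user deals all of $[1],\dots,[\mu^{q-1}]$ directly, at a cost of $q\kappa$ bits per server. Then $T=1$, and $q=O(\varepsilon^{-2})$ suffices. ∎

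## 4. Proof of Theorem 2

As in [16], we ask the queries of a classical many-server scheme sequentially. We interleave them with sum-box checks that force the servers to forget them.

### 4.1 Read slots and check slots

Let $P:\mathbb F^m\to\mathbb F$ be the multilinear extension of $x$. In a *slot*, each server receives a register $|y,c\rangle$ with $y\in\mathbb F^m$ and $c\in\mathbb F$. It applies the phase $\chi(cP(y))$ and returns the register.

The user keeps a register $U$ and prepares one of two states:
$$|\mathrm{read}(y)\rangle\propto\sum_{c\in\mathbb F^k}|y,c\rangle_U\bigotimes_j|y,c_j\rangle,$$
$$|\mathrm{check}\rangle\propto\sum_{y\in\mathbb F^m}\ \sum_{c_1+\dots+c_k=0}|y,c\rangle_U\bigotimes_j|y,c_j\rangle.$$

Honest servers leave the check state unchanged, since their phases cancel. The user tests this by projecting onto that state.

In a read slot, the user measures in the orthonormal family obtained by inserting the phase $\chi(a\sum_jc_j)$, for $a\in\mathbb F$. It rejects the complementary outcome. Honest servers produce $a=P(y)$.

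We need two facts.

- **(F1)** In either kind of slot, the values $c_j$ held by a proper subset of the servers are uniform and independent of $y$.
- **(F2)** If server $k$ is honest, a read slot cannot give an outcome $a\ne P(y)$. Its register $c_k$ and the user's copy remain in the pure state $\sum_{c_k}\chi(c_kP(y))|c_k,c_k\rangle$, which is orthogonal to the corresponding state for every other $a$.

### 4.2 The protocol

Let $w$ be a parameter and $R=6m+1$. Let $q$ be the least power of two exceeding $Rw$. The user chooses uniform $v_1,\dots,v_{6w}\in\mathbb F^m$ and sets
$$\gamma(\tau)=i+\sum_{j=1}^{6w}\tau^jv_j.$$
Let $y_1,\dots,y_{Rw}$ be the values of $\gamma$ at distinct nonzero field elements. Any $6w$ of these points are independent and uniform. Since $\deg(P\circ\gamma)\le6wm<Rw$, the values $P(y_\ell)$ determine $P(i)=x_i$. This is the classical interpolation scheme of [7].

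Each point $y_\ell$ is assigned two slots. An independent fair coin makes one of them $\mathrm{read}(y_\ell)$ and the other a check. Each of the $R$ rounds handles $w$ points. The user aborts if any slot fails, and otherwise interpolates.

Perfect correctness is immediate, and (F2) gives $0$-soundness. The communication is $O(kwm^2\log(wm))$ qubits.

### 4.3 Privacy

Purify the adversary, and let $\psi_0$ be its initial state. In round $r$ it applies an isometry $W_r$ to its memory and the registers it received. Let $O$ be the honest phase operation on those registers.

Let $z$ be an assignment of points to the $2w$ slots of the round, and let $c$ denote the corrupted servers' values $c_j$ in those slots. Write $|z,c\rangle$ for the corresponding basis state of their registers. Define
$$A_r(z)=\mathbb E_c\,\langle z,c|O^\dagger W_r|z,c\rangle,$$
with $c$ uniform. This is a contraction on the adversary's memory.

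By (F2), accepting a round means projecting onto the state that honest servers would return. The honest server's phase then cancels, and the user's copy of $(y,c)$ removes all off-diagonal terms. By (F1), acceptance therefore applies to the memory the average of $A_r(z)$ over the points in the check slots, with the read slots fixed.

Let $\sigma$ denote the user's coins. For a function $f$ of the points in all slots, let $E_\sigma f$ be its average over the check slots, with the read slots set to the $y_\ell$. Different rounds use disjoint slots. So the unnormalized memory after $r$ accepted rounds is
$$\psi_r=E_\sigma(A_r\cdots A_1\psi_0).$$

We approximate $\psi_r$ by a function of low degree, adapting the "bounded independence plus noise" method [11, 14]. Expand vector-valued functions in the characters $\chi(\xi\cdot z)$. The *weight* of $\xi$ is the number of slots in which it is nonzero.

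Put $g_0=\psi_0$ and write
$$A_rg_{r-1}=g_r+h_r,$$
where $g_r$ contains the terms of weight at most $w$. The terms of $h_r$ have weight greater than $w$ and at most $3w$. By Parseval's identity and induction, $g_r$ and $h_r$ have mean-square norm at most one on uniform inputs. Induction also gives
$$\psi_r-E_\sigma g_r=\sum_{j\le r}(E_\sigma A_r)\cdots(E_\sigma A_{j+1})\,E_\sigma h_j. \tag{6}$$

For fixed $\sigma$, the quantity $\|E_\sigma h_j\|^2$ is a sum of terms that each depend on at most $6w$ of the points $y_\ell$. Its expectation is therefore the same as for independent uniform points. That expectation is $\sum_\xi\|\hat h_j(\xi)\|^2$, summed over the $\xi$ supported on read slots.

A character of weight greater than $w$ is supported on read slots with probability at most $2^{-w}$ over $\sigma$. Hence $\mathbb E\|E_\sigma h_j\|^2\le2^{-w}$. The same reasoning gives $\mathbb E\|E_\sigma g_r\|^2\le1$. By (6), (2) and Cauchy–Schwarz,
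$$\mathbb E\,\big\||\psi_r\rangle\langle\psi_r|-|E_\sigma g_r\rangle\langle E_\sigma g_r|\big\|_1\le\eta:=2R\,2^{-w/2}. \tag{7}$$

Let $M_{r+1}$ be the state sent to the adversary in round $r+1$. It depends only on $\sigma$ and on $w$ of the points. Define
$$\rho_r=\mathbb E\,|\psi_r\rangle\langle\psi_r|,\qquad\rho_r^+=\mathbb E\big[|\psi_r\rangle\langle\psi_r|\otimes M_{r+1}\big].$$
By (7), replacing $\psi_r$ with $E_\sigma g_r$ changes either operator by at most $\eta$ in trace norm. After the replacement, and for fixed $\sigma$, each integrand is a sum of terms depending on at most $3w$ points. Its expectation is then independent of $i$.

Let $\mathcal N_r$ be the channel that applies $W_r$ and discards the returned registers. The adversary's subnormalized state on an abort in round $r$ is $\mathcal N_r(\rho_{r-1}^+)-\rho_r$. Its final state is the direct sum of these $R$ operators and $\rho_R$.

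The final state is therefore within $(2R+1)\eta$ in trace norm of an operator independent of $i$. Choosing $w=O(\lambda+\log m)$ makes this at most $2^{-\lambda}$. ∎

## 5. Proof of Theorem 3

**Protocol.** Let $R=m+1$, and let $q$ be the least power of two exceeding $R$. The user sets $y_r=i+\tau_rv$ for a uniform $v\in\mathbb F^m$ and distinct nonzero $\tau_1,\dots,\tau_R$. Round $r$ has $N$ slots. A uniformly chosen slot is $\mathrm{read}(y_r)$, and the others are checks.

A round *passes* if all checks pass and the returned registers of the read slot agree with the user's copy. The latter is a projective test that leaves an honest reply unchanged. The user then measures the read value, which affects only its output.

After the first failed round, the user silently sends only check slots. If nothing fails, it interpolates $x_i$. The protocol is perfectly correct.

**A factorization.** Call the two groups $\mathcal A$ and $\mathcal B$, and purify their strategies. Later messages do not depend on the read values. So, in computing the servers' state, we may treat the variables $c$ in the read slots as classical and uniform. Condition on them, on $v$, and on the read positions.

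As in Section 4.3, passing a round applies to the two memories an operator
$$\mathbb E_u[A(u)\otimes B(u)].$$
Here $u$ ranges over the contents of the slots, with the read slot fixed. The operators $A(u)$ and $B(u)$ are contractions, and $A(u)$ depends only on the part of $u$ sent to $\mathcal A$.

View the unnormalized joint memory after $r$ passed rounds as a matrix $\Psi_r$. Then $\Psi_r=\mathbb E_uA(u)\Psi_{r-1}B(u)^{\mathsf T}$, and the state of $\mathcal A$ is $\Psi_r\Psi_r^\dagger$. Define
$$D_0=(\Psi_0\Psi_0^\dagger)^{1/2},\qquad D_r=\mathbb E_uA(u)D_{r-1}A(u)^\dagger.$$
Writing $\|\cdot\|_p$ for Schatten norms, we have $\|D_r\|_2\le1$. We claim that
$$\Psi_r=D_r^{1/2}X_r\quad\text{with}\quad\|X_r\|_4\le1. \tag{8}$$

For $r=0$ this follows from the polar decomposition. For the inductive step, write $\Psi_r=\mathbf a\mathbf b$. Here $\mathbf a$ is the block row with entries $\sqrt{\Pr(u)}\,A(u)D_{r-1}^{1/2}$, and $\mathbf b$ is the block column with entries $\sqrt{\Pr(u)}\,X_{r-1}B(u)^{\mathsf T}$.

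Since $\mathbf a\mathbf a^\dagger=D_r$, we have $\mathbf a=D_r^{1/2}C$ for a contraction $C$. Also
$$\|\mathbf b\|_4^2=\|\mathbf b^\dagger\mathbf b\|_2\le\|X_{r-1}^\dagger X_{r-1}\|_2\le1.$$
Taking $X_r=C\mathbf b$ proves (8).

**The first factor is almost fixed.** Define $\bar D_r$ by the same recursion as $D_r$, but with $\mathcal A$'s part of every slot uniform. It is independent of $i$ and of the user's coins.

Consider $A(u)\bar D_{r-1}A(u)^\dagger$ as a function of $N$ independent uniform slots. Its centered conditional expectations given single slots are mutually orthogonal. Their mean-square Hilbert–Schmidt norms therefore sum to at most one.

The read position is uniform, and $\mathcal A$'s part of that slot is marginally uniform. By (F1) and the triangle inequality,
$$\mathbb E\|D_r-\bar D_r\|_2\le\mathbb E\|D_{r-1}-\bar D_{r-1}\|_2+N^{-1/2}.$$
Hence $\mathbb E\|D_r-\bar D_r\|_2\le RN^{-1/2}$ for all $r\le R$.

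For positive semidefinite matrices, $\|D^{1/2}-\bar D^{1/2}\|_4\le\|D-\bar D\|_2^{1/2}$ [5, Theorem X.1.3]. With (8) and Hölder's inequality, this gives
$$\mathbb E\big\|\Psi_r\Psi_r^\dagger-\bar D_r^{1/2}X_rX_r^\dagger\bar D_r^{1/2}\big\|_1\le2R^{1/2}N^{-1/4}. \tag{9}$$

**The next message is almost fresh.** Let $M$ be the state $\mathcal A$ receives when all slots are checks. Let $M_y$ be the state it receives when a random slot is $\mathrm{read}(y)$. Both are classical distributions.

Let $\rho_r$ be the full state of $\mathcal A$ after round $r$, including the failed branches. The joint state of its memory and its next message is $\rho_r\otimes M+\Delta$, where
$$\Delta=\mathbb E\big[\Psi_r\Psi_r^\dagger\otimes(M_{y_{r+1}}-M)\big].$$
Replacing $\Psi_r\Psi_r^\dagger$ by its approximation in (9) changes $\Delta$ by at most $4R^{1/2}N^{-1/4}$ in trace norm.

Put $Z(y)=\mathbb E[X_rX_r^\dagger\mid y_{r+1}=y]$, so that $\|Z(y)\|_2\le1$. Since $y_{r+1}$ is uniform, the modified $\Delta$ has trace norm
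$$\mathbb E_{z_1,\dots,z_N}\Big\|\bar D_r^{1/2}\Big(\frac1N\sum_jZ(z_j)-\mathbb EZ\Big)\bar D_r^{1/2}\Big\|_1\le N^{-1/2},$$
where the $z_j$ are independent and uniform. The bound follows from Hölder's inequality and the variance of a sample mean. Thus $\|\Delta\|_1\le5R^{1/2}N^{-1/4}$.

In each round, $\mathcal A$ applies a local channel to its memory and its message. Summing the errors, its final state is within $5R^{3/2}N^{-1/4}$ in trace norm of the state it would reach on independent copies of $M$. That state does not depend on $i$. The same argument applies to $\mathcal B$.

Take $N=\lceil625R^6\varepsilon^{-4}\rceil$. The communication is $O(kRNm\log q)$, which is the stated bound. ∎
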